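\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Critical exponents and phase diffusion in the $N$-player Kuramoto game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
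The Kuramoto Mean Field Game (MFG) passes from incoherence to synchronization when the interaction parameter crosses a critical value. Its stationary equilibria are now classified, but they do not reveal how the transition takes place among finitely many players.

We find the scaling limit of the $N$-player game at the transition, and show that its universality class depends on the patience of the players. For a fixed positive discount rate, the order parameter of every Markov closed-loop Nash equilibrium, and of the open-loop one, has size $N^{-1/4}$, and on the time scale $N^{1/2}$ it converges to an explicit diffusion in a quartic potential. For the ergodic cost, the order parameter of the open-loop equilibrium has size $N^{-1/3}$, and on the time scale $N^{1/3}$ it converges to the ground state diffusion of a planar quartic oscillator. The crossover is governed by a logarithmic Schr\"odinger equation. For every supercritical interaction, we prove that the open-loop equilibrium synchronizes and that its phase performs a Brownian motion on the time scale $N$, with an explicit variance.
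\medskip

\noindent{\footnotesize\textbf{AMS-Subject Classification}. 35Q89, 49N80, 60F17, 82C27, 91A15, 92B25}
\end{abstract}

\section{Introduction}

Synchronization in the noisy Kuramoto model is a phase transition, whose nature is read from the way the system depends on the number $N$ of oscillators. Below the critical coupling the order parameter has size $N^{-1/2}$. At the critical coupling it has size $N^{-1/4}$, and on the time scale $N^{1/2}$ it follows a diffusion in a quartic potential \cite{Dawson,CDP}. Above it, the oscillators gather around a fixed profile, whose phase performs a Brownian motion on the time scale $N$ \cite{BGP}. See \cite{Ban,MR} for recent developments.

In the game version of the model \cite{YMMS,CCS} each oscillator chooses its own velocity, and weighs the cost of control against the cost of being out of phase. Carmona, Cormier and Soner \cite{CCS} showed that the discounted MFG has a phase transition of its own. For the ergodic cost and strong interaction, Cesaroni and Cirant \cite{CC} proved that the self-organizing equilibrium is unique up to rotation, and locally stable among even solutions. They asked which phase is selected in long time when this symmetry is dropped. In the discounted case, Munoz \cite{Munoz} recently obtained uniqueness in the whole supercritical range, and H\"ofer \cite{Hofer} proved that all dynamic equilibria become incoherent below the threshold.

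These results concern a continuum of players. How does synchronization emerge among $N$ rational oscillators? Are the critical exponents those of the classical model? What becomes of the phase in the long run? The theory of the mean field limit does not reach these questions. The convergence and central limit theorems of \cite{CDLL,DLR} need a smooth solution of the master equation and a fixed horizon. The results of \cite{Lacker,CD,DJS} allow for several equilibria, but they are laws of large numbers on a fixed horizon. Long time estimates such as \cite{CZ} rest on monotonicity, which fails here.

\medskip

Let us introduce the game. Player $j\in\{1,\dots,N\}$ controls a phase in $\T=\R/2\pi\mathbb Z$,
\[
dX^j_t=\alpha^j_t\,dt+\sqrt2\,dW^j_t ,
\]
where the $W^j$ are independent Brownian motions, and pays per unit time
\[
\frac12|\alpha^j|^2+\frac{2\kappa}N\sum_l\sin^2\Big(\frac{X^j-X^l}2\Big)=\frac12|\alpha^j|^2+\kappa-\kappa\,Z(X)\cdot e^{iX^j},\qquad Z(x)=\frac1N\sum_le^{ix_l}.
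\]
Here $\kappa>0$, $z\cdot z'=\re(\bar zz')$ is the scalar product of $\C=\R^2$, and $Z$ is the \emph{order parameter}. Costs are discounted at rate $\beta\ge0$, and $\beta=0$ stands for the ergodic cost of \cite{CC}. The critical interaction of the MFG is
\[
\kappa_c=2(1+\beta).
\]
All integrals over $\T$ and $\T^N$ are taken with respect to the uniform probability measure.

\begin{definition}[Equilibria]\upshape
Let $\beta>0$. A \emph{closed-loop equilibrium} is a feedback $\alpha^j=-p^j(X)$, where $p^j=D_jv^j$ and $(v^1,\dots,v^N)$ is a classical solution of the Nash system
\begin{equation}\label{nash}
\beta v^j-\Delta v^j+\frac12|D_jv^j|^2+\sum_{l\ne j}D_lv^l\,D_lv^j=-\kappa\,Z\cdot e^{ix_j}\qquad\text{in }\T^N.
\end{equation}
Let $\beta\ge0$. The \emph{open-loop equilibrium} is generated by $p^j=D_j\Phi$, where $(\Phi,\lambda_N)$ is the solution of
\begin{equation}\label{hjb}
\beta\Phi-\Delta\Phi+\frac12|\nabla\Phi|^2+\lambda_N=-\frac{\kappa N}2|Z|^2\quad\text{in }\T^N,\qquad\int e^{-\Phi}=1.
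\end{equation}
In both cases $(X_t)_{t\in\R}$ is the stationary diffusion with generator $\cL=\Delta-p\cdot\nabla$, which describes the long run behavior from any initial state. We write $Z_t=Z(X_t)$.
\end{definition}

System \eqref{nash} has smooth solutions \cite{BF}. We assume neither that they are unique nor that they are symmetric. As for \eqref{hjb}, the game has an exact potential, with running cost $\frac12\sum_j|\alpha^j|^2-\frac{\kappa N}2|Z|^2$, and the control that minimizes it is a Nash equilibrium in open-loop strategies. This choice is canonical. On a finite horizon the open-loop equilibrium is unique, since it solves a nondegenerate forward-backward system \cite{Delarue}, and its feedback tends to $-\nabla\Phi$ as the horizon goes to infinity.

Our first main result concerns the ergodic game, and more generally very patient players. The parameters $\beta$ and $\kappa$ may depend on $N$. Processes converge in law for the locally uniform topology, and $B$ is a standard planar Brownian motion.

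\begin{theorem}\label{patient}
Assume that $N^{1/3}\beta\to b\in[0,\infty)$ and $\frac12N^{2/3}(\kappa-\kappa_c)\to\theta\in\R$. Let $\psi$ be the positive minimizer of
\begin{equation}\label{limitE}
\cE(\psi)=\int_{\R^2}|\nabla\psi|^2+b\,\psi^2\log\psi^2+\Big(\frac7{16}|y|^4-\theta|y|^2\Big)\psi^2\,dy,\qquad\int_{\R^2}\psi^2dy=1 .
\end{equation}
Then, in the open-loop equilibrium, $\big(N^{1/3}Z_{N^{1/3}s}\big)_{s\ge0}$ converges to the stationary diffusion
\[
dY_s=\nabla\log\psi(Y_s)\,ds+dB_s,\qquad Y_0\sim\psi^2dy .
\]
\end{theorem}

For $b=0$, $\psi$ is the ground state of the quartic oscillator $-\Delta+\frac7{16}|y|^4-\theta|y|^2$. The second main result shows that a fixed discount rate, however small, changes all the exponents. It holds for both notions of equilibrium.

\begin{theorem}\label{impatient}
Fix $\beta>0$, assume that $\frac12N^{1/2}(\kappa-\kappa_c)\to\theta\in\R$, and set
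\[
g=\frac{\beta^2+6\beta+7}{4(\beta+4)} .
\]
For each $N$ take any closed-loop equilibrium, or the open-loop equilibrium. Then $\big(N^{1/4}Z_{N^{1/2}s}\big)_{s\ge0}$ converges to the stationary diffusion
\begin{equation}\label{limitSDE}
dY_s=\frac1\beta\big(\theta-2g|Y_s|^2\big)Y_s\,ds+dB_s,
\end{equation}
whose law has density proportional to $\exp\big((\theta|y|^2-g|y|^4)/\beta\big)$.
\end{theorem}

In both theorems the rescaled order parameter is bounded in $L^4$, so its second moment converges too. In particular, at $\kappa=\kappa_c$, $\E|Z|^2$ is asymptotic to a positive constant times $N^{-1/2}$ if $\beta>0$, and times $N^{-2/3}$ if $\beta=0$. The reason is the forward-backward nature of the game. Heuristically, the order parameter obeys a \emph{second order} equation $\ddot Z=\beta\dot Z+O(|Z|^3)$. A positive discount makes it overdamped, and one recovers the exponents of the classical model. Without discount the inertial term takes over, and a new class appears.

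The third result answers, for the $N$-player game, the question of \cite{CC} on the selection of the phase. For $\kappa>\kappa_c$, let $\bar m$ be the density of the self-organizing stationary equilibrium of the MFG with $\int e^{i\xi}\bar m>0$ (see Section \ref{secphase}). Let $m^N_t$ be the empirical measure of $X_t$.

\begin{theorem}\label{phase}
Fix $\beta\ge0$, $\kappa>\kappa_c$ and $S>0$, and consider the open-loop equilibrium. With probability tending to one, $Z_t$ does not vanish on $[0,SN]$. If $\varphi_t$ is a continuous determination of its argument, then
\[
\sup_{t\le SN}\|m^N_t-\bar m(\cdot-\varphi_t)\|_{H^{-3}}\to0\quad\text{in probability},
\]
and $(\varphi_{Ns}-\varphi_0)_{s\le S}$ converges to a real Brownian motion with variance $2Ds$, where
\[
D=\frac{\int\bar m^{-1}}{\int\bar m^{-1}-1}.
\]
\end{theorem}

To our knowledge, these are the first scaling limits of this kind for a stochastic differential game. For $\beta=0$, the Hopf--Cole transform turns \eqref{hjb} into the ground state problem for $N$ quantum rotors. In that language the exponent $1/3$ is the one predicted for mean field quantum spin systems by Botet and Jullien \cite{BJ}. The rigorous Bogoliubov theory \cite{LNSS} needs a nondegenerate mean field minimizer, and does not apply at the threshold.

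Theorems \ref{patient} and \ref{phase} rest on an identity that reduces the potential energy of the $N$-player problem to a function of $Z$. In Theorem \ref{impatient} the difficulty is that \eqref{nash} has no variational structure, and that we have no solution of the master equation at our disposal. We introduce instead a test oscillator, who observes the players without influencing them. Its value function and its conditional law are smooth uniformly in $N$, and satisfy an identity that is coercive exactly up to $\kappa_c$. This identity is a stationary version of the convexity of the entropy along Schr\"odinger bridges \cite{Conforti}. We also borrow the comparison of the $v^j$ with a function of $(x_j,x)$ from \cite{CDLL}, exponential test functions from \cite{BF}, the elimination of fast modes from \cite{Dawson,CDP}, and the variational approach to diffusivity from \cite{KV}.

We do not prove Theorems \ref{patient} and \ref{phase} for closed-loop equilibria, and we do not treat the range $N^{-1/3}\ll\beta\ll1$. A formal computation suggests that, for $\beta=O(N^{-1/3})$, closed-loop equilibria have a different limit.

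\medskip

Section \ref{secpatient} contains the variational identity and the proof of Theorem \ref{patient}. Theorems \ref{impatient} and \ref{phase} are proved in Sections \ref{secimpatient} and \ref{secphase}. Three auxiliary lemmas are postponed to the appendix.

\paragraph{Notation.} Constants $c,C>0$ do not depend on $N$, which is large. We set $\delta=(\kappa_c-\kappa)/2$ and $Z_k=\frac1N\sum_je^{ikx_j}$ for integer $k$; the subscripts $t$ and $N^as$ always denote times. For densities, $I(\sigma)=\int|\nabla\sigma|^2/\sigma$, $H(\sigma|\gamma)=\int\sigma\log(\sigma/\gamma)$ and $H(\sigma)=H(\sigma|1)$; on $\T$ we write $z(m)=\int e^{i\xi}m$. Expectations of functions of $x$ refer to the invariant measure, so that $\E\cL f=0$ and $\E|\nabla f|^2=-\E f\cdot\cL f$. Finally,
\begin{equation}\label{cov}
\sum_j(\zeta\cdot D_jZ)\,D_jZ=\frac1{2N}\big(\zeta-\bar\zeta Z_2\big)\qquad\text{for }\zeta\in\C .
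\end{equation}
Hence the martingale part of $Z_t$ has covariance $\frac1N(\mathrm{Id}+O(|Z_2|))\,dt$.

\section{Critical fluctuations of patient players}\label{secpatient}

In this section we prove Theorem \ref{patient}. The open-loop equilibrium is reversible with respect to $\rho=e^{-\Phi}$, and we study $\rho$ through a variational principle. For every density $\sigma$ on $\T^N$ with $\sqrt\sigma\in H^1$, and every smooth vector field $w$,
\begin{equation}\label{square}
\frac12I(\sigma)=\frac12\int|\eta_\sigma|^2\sigma-\int\Big(\dive w+\frac12|w|^2\Big)\sigma,\qquad\eta_\sigma:=\nabla\log\sigma-w .
\end{equation}
Taking $w=-\nabla\Phi$ and using \eqref{hjb}, we find
\[
\cG(\sigma):=\frac12I(\sigma)+\beta H(\sigma)-\frac{\kappa N}2\int|Z|^2\sigma=\lambda_N+\frac12\int\Big|\nabla\log\frac\sigma\rho\Big|^2\sigma+\beta H(\sigma|\rho).
\]
Thus $\rho$ is the unique minimizer of $\cG$.

We build $w$ from the problem of one player in a constant field $h\in\C$,
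\begin{equation}\label{one}
\beta u_h-u_h''+\frac12|u_h'|^2+\lambda(h)=-h\cdot e^{i\xi}\quad\text{in }\T,\qquad m_h:=e^{-u_h},\quad\int m_h=1 .
\end{equation}
Its solution is smooth in $(\beta,h,\xi)$ for $\beta\ge0$, by the implicit function theorem. As above, $m_h$ minimizes $\frac12I(m)+\beta H(m)-h\cdot z(m)$, and the minimum is $\lambda(h)$. If $a>0$ and $w_j=-u'_{aZ}(x_j)$, then \eqref{one} gives
\begin{equation}\label{exact}
-\dive w-\frac12|w|^2=N\big(\lambda(aZ)+a|Z|^2\big)+\beta\sum_ju_{aZ}(x_j)-\Sigma .
\end{equation}
Here $\Sigma$ collects the derivatives that fall on $Z$, and $|\Sigma|\le C$ because $|D_jZ|=1/N$.

Let $(u^0_h,\lambda^0)$ be the solution of \eqref{one} with $\beta=0$, which is the problem studied in \cite{CC}. In the rest of this section, whatever the discount of the game,
\[
w_j=-(u^0_{2Z})'(x_j),\qquad\Lambda(z)=\lambda^0(2z)+|z|^2,\qquad\gamma=e^{N|Z|^2}.
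\]
Note that $\gamma$ is the Gibbs weight of the classical critical Kuramoto model.

\begin{proposition}\label{identity}
We have $\Lambda(z)=\frac7{16}|z|^4+O(|z|^6)$, $\Lambda(z)\ge c|z|^4$ for $|z|\le1$, and
\begin{equation}\label{wexp}
w_j=-2\im(\bar Ze^{ix_j})+\tfrac12\im(\bar Z^2e^{2ix_j})+O(|Z|^3).
\end{equation}
Moreover, for every $\sigma$,
\begin{equation}\label{Gid}
\cG(\sigma)+2=\frac12\int|\eta_\sigma|^2\sigma+\beta H(\sigma|\gamma)+\int\Big(N\Lambda(Z)+N\delta|Z|^2+O(|Z|^2)\Big)\sigma .
\end{equation}
\end{proposition}

\begin{proof}
For real $h$, solving \eqref{one} order by order gives, up to an additive constant,
\[
u^0_h=-h\cos\xi+\frac{h^2}{16}\cos2\xi+h^3\Big(\frac{\cos\xi}{16}-\frac{\cos3\xi}{144}\Big)+O(h^4).
\]
Therefore $\lambda^0(h)=-\frac12\int|(u^0_h)'|^2=-\frac14h^2+\frac7{256}h^4+O(h^6)$, as $\lambda^0$ is even. By rotation we get \eqref{wexp} and the expansion of $\Lambda$. By Lemma \ref{circle},
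\[
\lambda^0(h)\ge\min_{r\ge0}\Big(r^2+\frac{r^4}6-|h|r\Big)>-\frac{|h|^2}4\qquad\text{for }h\ne0 .
\]
So $\Lambda>0$ away from the origin, and the lower bound follows.

Since $D_j\bar Z=-ie^{-ix_j}/N$, the three terms in \eqref{wexp} contribute respectively $2$, $-|Z|^2$ and $O(|Z|^2)$ to $\Sigma$. Now \eqref{Gid} follows from \eqref{square}, from \eqref{exact} for $u^0$ and $a=2$, and from $\kappa/2=1+\beta-\delta$.
\end{proof}

The following consequence will be used in Section \ref{secimpatient}.

\begin{corollary}\label{olmoment}
Under the assumptions of Theorem \ref{impatient}, the open-loop equilibrium satisfies $\E|Z|^4\le C/N$.
\end{corollary}

\begin{proof}
The density $\sigma=\gamma/\int\gamma$ minimizes $H(\cdot|\gamma)$. By \eqref{wexp} we have $|\eta_\sigma|^2\le CN|Z|^4$, and by Lemma \ref{gibbs} we have $N\int|Z|^4\sigma\le C$. Thus $\cG(\rho)\le\cG(\sigma)$ and \eqref{Gid} give $\E[cN|Z|^4-C\sqrt N|Z|^2]\le C$.
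\end{proof}

From now on we work under the assumptions of Theorem \ref{patient}. Set
\[
\ell=N^{-1/3},\qquad y=Z/\ell,\qquad\gamma_N=\frac\pi{N\ell^2}\gamma .
\]
Dividing \eqref{Gid} by $\ell$ and dropping a constant, we see that $\rho$ minimizes
\[
\cE_N(\sigma)=\frac1{2\ell}\int|\eta_\sigma|^2\sigma+\frac\beta\ell H(\sigma|\gamma_N)+\int V_N\,\sigma .
\]
Here $V_N\ge c|y|^4-C$, and $V_N\to\frac7{16}|y|^4-\theta|y|^2$ uniformly for bounded $y$.

The functional \eqref{limitE} has a nonnegative minimizer $\psi$, by the direct method. It is unique: for $b>0$ the functional is strictly convex in $\psi^2$, and for $b=0$ the ground state is simple. It solves
\[
-\Delta\psi+\Big(\frac7{16}|y|^4-\theta|y|^2+b\log\psi^2\Big)\psi=\lambda\psi
\]
for some $\lambda$. Hence it is locally bounded, positive by the strong maximum principle, and smooth.

\begin{proposition}[Upper bound]\label{upper}
$\limsup_N\cE_N(\rho)\le\cE(\psi)$.
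\end{proposition}

\begin{proof}
By density, it is enough to prove the bound with $\psi$ replaced by any $\phi\in C_c^\infty(\R^2)$ with $\int\phi^2dy=1$. Consider the trial density
\[
\sigma=c_N\,\phi(y)^2e^{\omega}\gamma_N,\qquad\omega=-\frac N4\re(\bar Z^2Z_2).
\]
On its support $|\omega|\le CN^{-1/6}\sqrt N|Z_2|$. By Lemma \ref{gibbs}, for $f\in C_c(\R^2)$ we have
\[
\int f(y)e^\omega\gamma_N\to\int_{\R^2}f\,dy,\qquad\int|f(y)|\,|Z_2|^2e^\omega\gamma_N\le\frac CN .
\]
Hence $c_N\to1$, and the last two terms of $\cE_N(\sigma)$ converge to the last two terms of $\cE(\phi)$. By \eqref{wexp},
\[
D_j(N|Z|^2+\omega)-w_j=O(|Z||Z_2|+|Z|^3),
\]
and the sum of the squares of these errors has integral $O(\ell^2)$ with respect to $\sigma$. Finally, \eqref{cov} gives $|\nabla_x\phi(y)|^2=\frac\ell2|\nabla\phi|^2(y)\,(1+O(|Z_2|))$. Therefore $\frac1{2\ell}\int|\eta_\sigma|^2\sigma\to\int|\nabla\phi|^2dy$.
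\end{proof}

We write $\eta=\eta_\rho$, so that $\cL=\Delta+(w+\eta)\cdot\nabla$.

\begin{proposition}[A priori bounds]\label{apriori}
We have $\E|y|^4\le C$, $\E|\eta|^2\le C\ell$ and $\E|Z_2|^2\le C/N$. Moreover $r:=\Delta Z+w\cdot\nabla Z$ satisfies $\E|r|=o(\ell^2)$.
\end{proposition}

\begin{proof}
The entropy inequality reads
\begin{equation}\label{DV}
H(\rho|\gamma_N)\ge\E f(y)-\log\int e^{f(y)}\gamma_N .
\end{equation}
With $f=-|y|$ and Lemma \ref{gibbs}, it gives $H(\rho|\gamma_N)\ge-\E|y|-C$. The first two bounds now follow from Proposition \ref{upper}. By \eqref{wexp},
\[
\cL Z_3=-9Z_3+O\big(|Z|+|\eta|/\sqrt N\big),\qquad\cL Z_2=-4Z_2+O\big(|Z|^2+|Z||Z_3|+|\eta|/\sqrt N\big).
\]
We use $-\E Z_k\cdot\cL Z_k=\E|\nabla Z_k|^2=k^2/N$. For $k=3$ we get $\E|Z_3|^2\le C\ell^2$. Since $|Z_3|\le1$, this implies $\E|Z|^2|Z_3|^2\le C\ell^3$. For $k=2$ we then get $\E|Z_2|^2\le C\ell^3=C/N$. In $r$ the linear terms cancel, and
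\[
r=O\big(|Z||Z_2|+|Z|^2|Z_3|+|Z|^3\big).
\]
Hence $\E|r|\le C\ell^{5/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{patient}]
Along a subsequence, the law of $y$ converges to some $\mu$. For $\zeta\in C_c^\infty(\R^2;\R^2)$ consider the vector field $\Xi_j=\ell^{-1}\zeta(y)\cdot D_jZ$. Integration by parts, \eqref{cov} and Proposition \ref{apriori} give
\[
\E[\eta\cdot\Xi]=-\E[\dive\Xi+w\cdot\Xi]=-\frac\ell2\E\dive\zeta(y)-\frac1\ell\E[\zeta(y)\cdot r]+o(\ell)=-\frac\ell2\int\dive\zeta\,d\mu+o(\ell).
\]
Similarly $\E|\Xi|^2=\frac\ell2\int|\zeta|^2d\mu+o(\ell)$. Therefore
\begin{equation}\label{proj}
0\le\frac1{2\ell}\E|\eta-\Xi|^2=\frac1{2\ell}\E|\eta|^2+\int\Big(\frac12\dive\zeta+\frac14|\zeta|^2\Big)d\mu+o(1).
\end{equation}
By the dual formula for the Fisher information, $\mu=\phi^2dy$ with $\phi\ge0$, $\phi\in H^1$, and
\[
\liminf\frac1{2\ell}\E|\eta|^2\ge\int|\nabla\phi|^2dy .
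\]
Next we take $f+|y|\in C_c^\infty$ in \eqref{DV}, pass to the limit by Lemma \ref{gibbs}, and maximize over $f$. This gives $\liminf\frac\beta\ell H(\rho|\gamma_N)\ge b\int\phi^2\log\phi^2dy$. The potential term is lower semicontinuous too. Adding up and using Proposition \ref{upper}, we obtain $\cE(\phi)\le\cE(\psi)$. Thus $\phi=\psi$, the whole sequence converges, and $\frac1{2\ell}\E|\eta|^2\to\int|\nabla\psi|^2dy$. Going back to \eqref{proj},
\begin{equation}\label{strong}
\lim_N\frac1{2\ell}\E|\eta-\Xi|^2=\frac14\|\zeta-2\nabla\log\psi\|^2_{L^2(\mu)} .
\end{equation}

By It\^o's formula, $Y^N_s=Z_{s/\ell}/\ell$ satisfies
\[
Y^N_s=Y^N_0+\int_0^s\ell^{-2}\big(r+\eta\cdot\nabla Z\big)(X_{\tau/\ell})\,d\tau+B^N_s .
\]
The martingale $B^N$ converges to $B$, by \eqref{cov}. The function $\ell^{-2}r$ tends to $0$ in $L^1$, and $|\ell^{-2}\eta\cdot\nabla Z|\le\ell^{-1/2}|\eta|$ is bounded in $L^2$. Hence $(Y^N,B^N)$ is tight. By \eqref{cov} we have $\ell^{-2}\,\Xi\cdot\nabla Z=\frac12\zeta(y)+O(|Z_2|)$. So \eqref{strong} shows that every limit point satisfies
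\[
\E\Big|Y_s-Y_0-\frac12\int_0^s\zeta(Y_\tau)\,d\tau-B_s\Big|\le Cs\,\|\zeta-2\nabla\log\psi\|_{L^2(\mu)} .
\]
Letting $\zeta\to2\nabla\log\psi$ in $L^2(\mu)$, we find that $Y$ solves the stated equation. Its drift is locally Lipschitz, so the law of $Y$ is determined.
\end{proof}

\section{Critical fluctuations under discounting}\label{secimpatient}

In this section we prove Theorem \ref{impatient}. Now $\beta>0$ is fixed and $|\delta|\le CN^{-1/2}$. The proof has three steps:
\begin{itemize}
\item Lemma \ref{orders}: for an arbitrary feedback, all Fourier modes other than the first are quadratically small;
\item Propositions \ref{closed} and \ref{open}: in equilibrium $\E|Z|^4\le C/N$, and the feedback is very close to that of a test oscillator;
\item the fast modes are eliminated from the drift of $Z$.
\end{itemize}

Consider an additional oscillator with phase $\xi$, who observes $X$ but does not influence it. Its value function $U(\xi,x)$ is the smooth solution of
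\begin{equation}\label{ghost}
(\beta-\cL)U=U''-\frac12|U'|^2-\kappa\,Z\cdot e^{i\xi}\qquad\text{in }\T\times\T^N .
\end{equation}
Primes and Sobolev norms refer to $\xi$, while $\cL$ and $D_j$ act on $x$. By the maximum principle, $|U|,|U'|\le\kappa/\beta$. We set
\[
q^j=p^j-U'(x_j,x),\qquad Q=\frac1N\sum_j|q^j|,\qquad\Gamma_j=\|D_jU\|_{H^3},\qquad\Gamma^2=\sum_j\Gamma_j^2 .
\]
Write $U=-\sum_kA_k(x)e^{-ik\xi}$. Let $U^\perp$ be $U$ without the modes $k=\pm1$, and let $P=A_1-Z$. For $k\ge1$,
\begin{align}
\cL Z_k&=-k^2Z_k+k\sum_ll\,A_lZ_{k-l}+O(kQ),\label{Zk}\\
\cL A_k&=(\beta+k^2)A_k+\frac12\sum_ll(k-l)A_lA_{k-l}-\frac\kappa2Z\,\mathbf 1_{k=1}.\label{Ak}
\end{align}

We measure sizes in terms of
\[
\eps^4=\E|Z|^4+\E Q^2+\frac1N .
\]
For $n=1,\dots,4$ we write $f=O_n$ if $\E|f|^{4/n}\le C\eps^4$. By H\"older's inequality, $O_nO_{n'}=O_{n+n'}$ when $n+n'\le4$. A uniformly bounded function that is $O_n$ is also $O_{n'}$ for $n'\le n$. We will often use that $\beta(\beta-\cL)^{-1}$ preserves positivity and contracts every $L^p$ norm.

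\begin{lemma}\label{orders}
For every $s$, and uniformly in $k$, the following holds.
\begin{enumerate}
\item[(i)] $\|U'\|_{H^s}\le C$, $\E\|U'\|^4_{H^s}\le C\,\E|Z|^4$, and $Z_k=O_1$ for $k\ge1$.
\item[(ii)] The functions $\|U^\perp\|_{H^s}$, $P$, $\cL Z$, $\Gamma$, and $Z_k$ for $k\ge2$, are $O_2$.
\item[(iii)] With $\mathcal R$ denoting uniformly bounded functions that are $O_4$,
\begin{align}
\cL Z&=P-\bar A_1Z_2+2\bar ZA_2+\mathcal R+O(Q),\label{LZ}\\
\cL P&=\beta P+\delta Z+\bar A_1Z_2-2(\bar A_1+\bar Z)A_2+\mathcal R+O(Q).\label{LP}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=\partial_\xi^nU'$, and let $\|\cdot\|$ be the norm of $L^2(\T)$. By \eqref{ghost},
\[
(2\beta-\cL)\|f\|^2\le-2\|f'\|^2+\int f'\,\partial_\xi^n(|U'|^2)+C|Z|\,\|f\| .
\]
For $n=0$ the integral vanishes, and by Poincar\'e's inequality the right hand side is at most $C|Z|^2$. For $n\ge1$ we have $\|\partial^n_\xi(|U'|^2)\|\le C\|U'\|_\infty\|f\|$, and by interpolation the right hand side is at most $C(\|U'\|^2+|Z|^2)$. Applying the resolvent, we get the bounds on $U'$. The sum in \eqref{Zk} is bounded by $\|U'\|_\infty$. Thus $\E\cL|Z_k|^4=0$ gives
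\[
\E|Z_k|^4\le C\,\E\big[|Z_k|^3(\|U'\|_\infty+Q)\big]+C/N .
\]
Since $|Z_k|\le1$, Young's inequality completes the proof of (i).

The forcing term in \eqref{ghost} contains only the modes $\pm1$. Testing the equation with $U^\perp$ in $H^s$, we obtain
\[
\E\Big[\beta\|U^\perp\|_{H^s}^2+\sum_j\|D_jU^\perp\|^2_{H^s}\Big]\le C\,\E\big[\|U^\perp\|_{H^s}\|U'\|_{H^s}^2\big].
\]
So the left hand side is at most $C\eps^4$. For $k\ge2$, the sum in \eqref{Zk} equals $A_1Z_{k-1}-\bar A_1Z_{k+1}+O(\|U^\perp\|_{H^2})$, which is $O_2$. Then $\E\cL|Z_k|^2=0$ yields $Z_k=O_2$.

Take $k=1$ in \eqref{Zk} and \eqref{Ak}. Every term with $l\notin\{-1,0,1,2\}$ is a product of two modes whose indices have modulus at least $2$. These terms sum to a remainder $\mathcal R$, because $|A_l|\le C|l|^{-s}\|U^\perp\|_{H^s}$. This proves (iii). In particular $\cL Z-P$ and $\cL P-\beta P$ are $O_2$. Testing with $P$, we get $\E[|P|^2+|\nabla P|^2]\le C\eps^4$. Finally $|\nabla A_1|\le|\nabla P|+N^{-1/2}$, and so $\Gamma=O_2$.
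\end{proof}

The next lemma bounds the effect of a player's own influence on its strategy.

\begin{lemma}\label{pivot}
In every closed-loop equilibrium, $\E Q^2\le C\eps^4/N$.
\end{lemma}

\begin{proof}
Let $R=v^j-U(x_j,x)$. The maximum principle gives $|v^j|\le\kappa/\beta$, so $|R|\le C$. Equation \eqref{nash} reads $(\beta-\cL)v^j=\frac12|p^j|^2-\kappa Z\cdot e^{ix_j}$. Subtracting \eqref{ghost}, we obtain
\[
\cL R=\beta R-\frac12|q^j|^2-2(D_jU')(x_j,x),\qquad q^j=D_jR+(D_jU)(x_j,x).
\]
In particular $\frac12|q^j|^2\le|\nabla R|^2+C\Gamma_j^2$. The function $\phi(R)=\cosh2R$ satisfies $\phi''-|\phi'|\ge2$, $R\phi'(R)\ge4R^2$ and $|\phi'(R)|\le C|R|$. Therefore $\E\cL\phi(R)=0$ gives
\[
\E\big[2|\nabla R|^2+4\beta R^2\big]\le C\,\E\big[\Gamma_j^2+|R|\,\Gamma_j\big].
\]
Hence $\E|q^j|^2\le C\,\E\Gamma_j^2$. Summing over $j$, we get $\E Q^2\le\frac CN\E\Gamma^2\le C\eps^4/N$.
\end{proof}

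We come to the main estimate. It is global, and this is where the value of $\kappa_c$ matters beyond the linearization.

\begin{proposition}\label{closed}
In every closed-loop equilibrium, $\eps^4\le C/N$, and $Q$ is both $O_3$ and $O_4$.
\end{proposition}

\begin{proof}
By Lemma \ref{pivot} we have $\eps\le C$, $\E Q^2\le C/N$ and $(\E Q^2)^{1/2}\le C\eps^4$. The last bound gives the claim on $Q$.

\emph{Step 1: the law of the test oscillator.} Write $U_t=U(\cdot,X_t)$, and let $\mathcal P_{\tau,t}$ be the solution operator of the Fokker--Planck equation
\begin{equation}\label{FP}
\partial_t\fm=\fm''+(U_t'\,\fm)'\qquad\text{in }\T .
\end{equation}
The drift is bounded in every $H^s$ by a deterministic constant. So the kernel of $\mathcal P_{\tau,\tau+1}$ is smooth and bounded below, with deterministic bounds. By Doeblin's argument and parabolic regularity,
\begin{equation}\label{doeblin}
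\|\mathcal P_{\tau,t}\mu\|_{H^{-2}}\le Ce^{-c(t-\tau)}\|\mu\|_{H^{-2}}\qquad\text{if $\mu$ has zero mass}.
\end{equation}
Hence $\fm_t=\lim_{\tau\to-\infty}\mathcal P_{\tau,t}1$ exists. It is an adapted solution of \eqref{FP}, jointly stationary with $X$, bounded in every $C^k(\T)$ and bounded below. Set $\nu=m^N-\fm$. We claim that
\begin{equation}\label{nu}
\E\|\nu\|^2_{H^{-2}}\le C/N .
\end{equation}
By It\^o's formula, $m^N$ solves \eqref{FP} with an additional source. The $k$-th Fourier coefficient of this source is $O(|k|Q)\,dt+dM_k$, where $M_k$ is a martingale and $d\langle M_k\rangle=2k^2dt/N$. Let $\nu^*$ be the stationary solution of zero mass of the \emph{heat} equation with this source. Its Fourier coefficients satisfy $\E|\nu^*_k|^2\le C/N$, and so $\E\|\nu^*\|_{H^{-1}}^2\le C/N$. The difference $\nu-\nu^*$ is a stationary solution of \eqref{FP} with source $(U'\nu^*)'$. Duhamel's formula and \eqref{doeblin} give \eqref{nu}.

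\emph{Step 2: a coercive identity.} Let $\fz=z(\fm)$. Using \eqref{ghost} and \eqref{FP}, we compute
\begin{align*}
d\int\fm\,U''&=\Big(\int\fm\,|U''|^2+\beta\int\fm\,U''-\kappa\,Z\cdot\fz\Big)dt+\text{martingale},\\
\frac d{dt}H(\fm)&=-I(\fm)+\int\fm\,U'',\\
\frac d{dt}I(\fm)&=-2\int\fm\,|(\log\fm)''|^2-2\int\fm\,(\log\fm)''\,U''.
\end{align*}
By stationarity, the three drifts have zero mean. The third identity and the Cauchy--Schwarz inequality give $\E\int\fm|(\log\fm)''|^2\le\E\int\fm|U''|^2$. Combining this with the first two,
\[
\E\Big[\int\fm\,|(\log\fm)''|^2+\beta I(\fm)\Big]\le\kappa\,\E[Z\cdot\fz].
\]
By Lemma \ref{circle}, the left hand side is at least $\E[\kappa_c|\fz|^2+\frac13|\fz|^4]$. With $\zeta=Z-\fz$, we obtain
\begin{equation}\label{virial}
\frac13\E|\fz|^4\le-2\delta\,\E|\fz|^2+\kappa\,\E[\zeta\cdot\fz].
\end{equation}

\emph{Step 3: decorrelation.} By \eqref{nu}, $\E|\zeta|^4\le4\E|\zeta|^2\le C/N$, and so $\fz=O_1$. The first Fourier mode of $\nu$ satisfies
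\[
d\zeta=(-\zeta+e)\,dt+dM_1,\qquad|e|\le C\|U'\|_{H^2}\|\nu\|_{H^{-2}}+Q .
\]
The process $\fz$ is differentiable in time, with $\dot\fz=\cL Z+\zeta-e=O_2$. Since $\zeta\cdot\fz$ is stationary,
\[
\E[\zeta\cdot\fz]=\E[e\cdot\fz]+\E[\zeta\cdot\dot\fz]\le C\eps^2N^{-1/2}.
\]
Here we used $|\fz|\,\|U'\|_{H^2}=O_2$, estimate \eqref{nu} and Lemma \ref{pivot}. Also $|\delta|\,\E|\fz|^2\le C\eps^2N^{-1/2}$. Hence \eqref{virial} gives $\eps^4\le C\eps^2N^{-1/2}+C/N$, and the conclusion follows.
\end{proof}

\begin{proposition}\label{open}
The conclusion of Proposition \ref{closed} also holds for the open-loop equilibrium.
\end{proposition}

\begin{proof}
Differentiating \eqref{hjb}, we get $(\beta-\cL)p^j=\kappa\im(\bar Ze^{ix_j})$. So $p^j$ and $q^j$ are uniformly bounded. Subtracting the $\xi$-derivative of \eqref{ghost},
\[
(\beta-\cL)q^j=-U''(x_j,x)\,q^j+2(D_jU'')(x_j,x).
\]
Therefore
\[
\beta\,\E|q^j|\le\frac\beta2\E|q^j|+C\,\PP\big(\|U''\|_\infty>\beta/2\big)+C\,\E\Gamma_j .
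\]
Averaging over $j$, and using Lemma \ref{orders} and Corollary \ref{olmoment}, we obtain $\E Q\le C/N+C\eps^2N^{-1/2}$. Since $Q$ is bounded, the same estimate holds for $\E Q^2$, and hence for $\eps^4$. Thus $\eps^4\le C/N$ and $\E Q\le C/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{impatient}]
We now know that $\eps^4$ is of order $1/N$, and that $Q$ is $O_3$ and $O_4$. By \eqref{LP}, $(\beta-\cL)P=O_3$, so $P$ and $\cL P$ are $O_3$. We write
\[
f\simeq f'\qquad\text{if}\quad f-f'=\cL h+O_4\quad\text{for some $h$ such that $h$ and $\cL h$ are $O_3$}.
\]
We may replace $A_1$ by $Z$ in \eqref{LZ} and \eqref{LP}, at the price of an error $O_4$. Thus
\begin{equation}\label{first}
\cL Z\simeq P-\bar ZZ_2+2\bar ZA_2,\qquad\beta P\simeq-\delta Z-\bar ZZ_2+4\bar ZA_2 .
\end{equation}
Equations \eqref{Zk} and \eqref{Ak} with $k=2$ give
\[
\cL Z_2=-4Z_2+2Z^2+4A_2+O_3,\qquad\cL A_2=(4+\beta)A_2+\tfrac12Z^2+O_3,
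\]
and both $\cL Z_2$ and $\cL A_2$ are $O_2$. We apply the product rule to $h=\bar ZZ_2$ and $h=\bar ZA_2$. The terms $Z_2\,\cL\bar Z$ and $A_2\,\cL\bar Z$ are $O_3$ and $O_4$. So are the gradient terms, which are bounded by $C(N^{-1}+N^{-1/2}\Gamma)$. We obtain
\[
\bar ZA_2\simeq-\frac{|Z|^2Z}{2(4+\beta)},\qquad\bar ZZ_2\simeq\frac12|Z|^2Z+\bar ZA_2 .
\]
Substituting in \eqref{first},
\[
\beta\,\cL Z\simeq-\delta Z-\Big(\frac{1+\beta}2+\frac{3+\beta}{2(4+\beta)}\Big)|Z|^2Z=-\delta Z-2g|Z|^2Z .
\]

We integrate along the process up to time $S\sqrt N$. The term $O_4$ contributes $O(N^{-1/2})$ in $L^1$. By Lemma \ref{timeint}, the term $\cL h$ contributes $O(N^{3/8}N^{-3/4})$ in $L^{4/3}$, uniformly in time. Both are $o(N^{-1/4})$. Therefore $Y^N_s=N^{1/4}Z_{\sqrt Ns}$ satisfies
\[
Y^N_s=Y^N_0+\frac1\beta\int_0^s\big(-\sqrt N\delta-2g|Y^N_\tau|^2\big)Y^N_\tau\,d\tau+B^N_s+o(1),
\]
uniformly on $[0,S]$ in probability. The martingale $B^N$ converges to $B$, by \eqref{cov}. The integrand is bounded in $L^{4/3}$, so $(Y^N,B^N)$ is tight. Since $-\sqrt N\delta\to\theta$, every limit point is a stationary solution of \eqref{limitSDE}, and such a solution is unique in law.
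\end{proof}

\section{Diffusion of the phase}\label{secphase}

In this section we prove Theorem \ref{phase}. The parameters $\beta\ge0$ and $\kappa>\kappa_c$ are fixed, and $\rho=e^{-\Phi}$. By uniqueness, $\rho$ is invariant under permutations and under common rotations of the $x_j$.

The stationary equilibria of the MFG are the densities $m_{\kappa z}$ with $z=z(m_{\kappa z})$. For $\beta>0$, Munoz \cite[Theorem 1.1]{Munoz} proved that $h\mapsto z(m_h)$ is strictly concave on $[0,\infty)$. Letting $\beta\to0$, we see that it is concave for $\beta=0$. It is then strictly concave, being real analytic, bounded and not constant. Its slope at the origin is $1/\kappa_c$. So $r=z(m_{\kappa r})$ has exactly one positive solution $\bar r$, and $\bar m=m_{\kappa\bar r}$. For $\beta=0$ and large $\kappa$ this is the uniqueness theorem of \cite{CC}. Since $\nabla\lambda(h)=-z(m_h)$, the function
\[
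\Lambda_\kappa(z)=\lambda(\kappa z)+\frac\kappa2|z|^2
\]
attains its minimum exactly on the circle $|z|=\bar r$.

For $Z\ne0$ let $\varphi=\arg Z$ and $d_N=\|m^N-\bar m(\cdot-\varphi)\|^2_{H^{-3}}$, and set $d_N=+\infty$ if $Z=0$. Let $\rho_j=\rho/\int\rho\,dx_j$ be the conditional density of $x_j$ given the other phases.

\begin{proposition}\label{static}
We have $C^{-1}\le\rho_j\le C$. Moreover $d_N\to0$ and $\rho_1(x)-\bar m(x_1-\varphi)\to0$ in probability.
\end{proposition}

\begin{proof}
We differentiate \eqref{hjb} twice in $x_j$ and evaluate at a maximum point of $D_j^2\Phi$. This gives $D_j^2\Phi\le\sqrt\kappa$. By periodicity $|D_j\Phi|\le2\pi\sqrt\kappa$, and the bounds on $\rho_j$ follow.

Take $w_j=-u'_{\kappa Z}(x_j)$ and $\eta=\nabla\log\rho-w$. By \eqref{square} and \eqref{exact},
\[
\cG(\rho)=\frac12\E|\eta|^2+N\,\E\Lambda_\kappa(Z)+\beta H(\rho|\tilde\gamma)+O(1),\qquad\tilde\gamma=\prod_jm_{\kappa Z}(x_j).
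\]
Replacing $Z$ by the nearest point of a grid of mesh $1/N$ changes $\tilde\gamma$ by a bounded factor. Hence $\int\tilde\gamma\le CN^2$, and $H(\rho|\tilde\gamma)\ge-C\log N$. On the other hand, $\cG(\rho)\le\cG(\bar m^{\otimes N})=N\Lambda_\kappa(\bar r)+O(1)$. Thus $|Z|\to\bar r$ in probability and, by symmetry, $\E|\eta_1|^2\le C\log N/N$.

Since $\rho_1\ge C^{-1}$, it follows that $\E\int|D_1\log\rho_1+u'_{\kappa Z}(x_1)|^2dx_1\to0$. As $x_1$ varies, $Z$ moves by at most $2/N$. Both $\rho_1$ and $m_{\kappa Z}$ have unit mass. Therefore
\begin{equation}\label{conditional}
\sup_{x_1}|\rho_1(x)-\bar m(x_1-\varphi)|\to0\qquad\text{in probability}.
\end{equation}
Let now $f\in C^1(\T)$ with $\int f\bar m=0$. Let $\chi_0$ be a smooth function of $|Z|$ that equals $1$ near $\bar r$ and vanishes near $0$, and set $G=\frac{\chi_0}N\sum_jf(x_j-\varphi)$. By symmetry, $\E G^2=\E[G\,\chi_0\,f(x_1-\varphi)]$. Where the integrand does not vanish, $G$, $\chi_0$ and $\varphi$ vary by $O(1/N)$ as $x_1$ varies. Conditioning on the other phases and using \eqref{conditional}, we get $\E G^2\to0$. Applying this to each Fourier mode, we conclude that $d_N\to0$.
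\end{proof}

\begin{proof}[Proof of Theorem \ref{phase}]
Since $X$ is stationary and reversible, the Stratonovich integral of a $C^1$ vector field $\Upsilon$ along $X$ is half the difference of a forward and a backward martingale \cite{LZ}. By Doob's inequality,
\begin{equation}\label{LZineq}
\E\sup_{t\le SN}\Big|\int_0^t\Upsilon(X)\circ dX\Big|^2\le CSN\,\E|\Upsilon|^2 .
\end{equation}
Fix $a>0$ so small that $d_N\le a$ implies $|Z|\ge\bar r/2$. Let $\chi$ be a smooth function of $d_N$, equal to $1$ for $d_N\le a/2$ and to $0$ for $d_N\ge a$. Then $\E|\nabla\chi|^2\le\frac CN\PP(d_N>a/2)=o(1/N)$. By \eqref{LZineq} with $\Upsilon=\nabla\chi$, with probability tending to one $\chi(X_t)>0$ for all $t\le SN$. As $a$ is arbitrarily small, this proves the first two assertions.

Let $c_0=(\int\bar m^{-1})^{-1}\in(0,1)$, so that $D=1/(1-c_0)$. The function $\vartheta=D(1-c_0/\bar m)$ satisfies
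\[
\int\vartheta=0,\qquad\int\vartheta\,\bar m=1,\qquad\int\vartheta^2\bar m=D .
\]
Let $f$ be the periodic primitive of $\vartheta$ with $\int f\bar m=0$, and set $G=\frac1N\sum_jf(x_j-\varphi)$. By the first part of the proof, $\sup_{t\le SN}|G(X_t)|\to0$ in probability. Moreover
\[
D_j(\varphi+G)=\frac1N\vartheta(x_j-\varphi)+\Big(1-\frac1N\sum_l\vartheta(x_l-\varphi)\Big)D_j\varphi,\qquad|D_j\varphi|\le\frac1{N|Z|}.
\]
We compare this gradient with the vector field
\[
\Theta_j=\frac DN\Big(1-\frac{c_0}{\rho_j}\Big).
\]
By Proposition \ref{static}, $\Upsilon=\chi\,\nabla(\varphi+G)-\Theta$ satisfies $\E|\Upsilon|^2=o(1/N)$, and $N|\Theta|^2\to D$ in $L^1$. So \eqref{LZineq} gives, uniformly for $t\le SN$ and in probability,
\[
\varphi_t-\varphi_0=\int_0^t\Theta(X)\circ dX+o(1).
\]
Finally, $\dive(\rho\,\Theta)=0$. Indeed $\sum_jD_j\rho=0$ by rotation invariance, and $\rho/\rho_j$ does not depend on $x_j$. Therefore the Stratonovich integral equals the martingale $\sqrt2\int_0^t\Theta(X)\cdot dW$. Its quadratic variation at time $Ns$ converges to $2Ds$, and the martingale central limit theorem concludes the proof.
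\end{proof}

\appendix
\section{Two inequalities and the critical Gibbs measure}

The first lemma is a form, with remainder, of the computation behind the logarithmic Sobolev inequality on the circle \cite{EY}.

\begin{lemma}\label{circle}
Every smooth positive probability density $m$ on $\T$ satisfies
\[
\int m\,|(\log m)''|^2\ge I(m)+\frac1{12}I(m)^2,\qquad I(m)\ge2|z(m)|^2+\frac13|z(m)|^4 .
\]
\end{lemma}

\begin{proof}
Let $\phi=\sqrt m$, so that $I(m)=4\int\phi'^2$. Since $\int\phi''\phi'^2/\phi=\frac13\int\phi'^4/\phi^2$,
\[
\int m\,|(\log m)''|^2=4\int\phi''^2+\frac43\int\frac{\phi'^4}{\phi^2}.
\]
The Poincar\'e and Cauchy--Schwarz inequalities give the first claim. Along the heat flow $m_t$ we thus have $\dot I\le-2I(1+I/12)$, so $e^{2t}I/(1+I/12)$ is nonincreasing. It tends to $2|z(m)|^2$, because $m_t=1+2e^{-t}z(m)\cdot e^{i\xi}+O(e^{-4t})$ in $C^1$. Hence $I(m)\ge2|z(m)|^2(1+I(m)/12)$, which implies the second claim.
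\end{proof}

\begin{lemma}\label{gibbs}
Let $\gamma$, $\gamma_N$, $\ell$ and $y$ be as in Section \ref{secpatient}. Then
\[
\int|Z|^4\gamma\le\frac CN\int\gamma,\qquad\int e^{-|y|+\sqrt N|Z_2|}\gamma_N\le C .
\]
If $f:\R^2\to\R$ is such that $fe^{|\cdot|}$ is bounded and uniformly continuous, then $\int f(y)\gamma_N\to\int_{\R^2}f\,dy$.
\end{lemma}

\begin{proof}
We use the Gaussian transform, as in \cite{EN}. Let $K(z)=\frac N\pi e^{-N|z|^2}$. Let $\E_z$ be the expectation under which the $x_j$ are independent, with density proportional to $e^{2z\cdot e^{i\xi}}$. For nonnegative $F$ on $\C$ and $\Psi$ on $\T^N$, Fubini's theorem gives
\begin{equation}\label{HS}
\int(F*K)(Z)\,\Psi\,\gamma=\frac N\pi\int_\C F(z)\,\Omega(z)^N\,\E_z\Psi\,dz,\qquad\Omega(z)=e^{-|z|^2}\sum_{n\ge0}\frac{|z|^{2n}}{(n!)^2}.
\end{equation}
Note that $\Omega(z)=1-\frac14|z|^4+O(|z|^6)$ and $\Omega(z)\le e^{-c\min(|z|^4,|z|^2)}$. The first bound follows by taking $\Psi=1$, with $F=1$ and with $F=|z|^4\le F*K$.

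In the variable $y$, the kernel $K$ has variance $O(\ell)$. Hence $F=f(\cdot/\ell)$ satisfies $|F*K-F|\le o(1)\,e^{-|y|}$, and $F=e^{-|\cdot|/\ell}$ satisfies $F\le2F*K$. We have $\E_zZ_2=O(\min(|z|^2,1))$, so Hoeffding's inequality gives
\[
\E_ze^{\sqrt N|Z_2|}\le Ce^{C\sqrt N\min(|z|^2,1)}\le C\,\Omega(z)^{-N}.
\]
Inserting this in \eqref{HS}, we get the second bound. The last assertion follows from \eqref{HS} by dominated convergence, since $\Omega(\ell y)^N\le1$ and $\Omega(\ell y)^N\to1$.
\end{proof}

\begin{lemma}\label{timeint}
Let $h$ be smooth on $\T^N$, and let $n\ge1$ be an integer. Then, with a universal constant $C$,
\[
\E\sup_{t\le n}\Big|\int_0^t\cL h(X_\tau)\,d\tau\Big|^{4/3}\le Cn\,\E\big[|h|^{4/3}+|\cL h|^{4/3}\big].
\]
\end{lemma}

\begin{proof}
Let $a=\E[|h|^{4/3}+|\cL h|^{4/3}]$. At integer times, $\int_0^k\cL h=h(X_k)-h(X_0)-M_k$, where $M$ is a martingale. By stationarity, $\E|M_{k+1}-M_k|^{4/3}\le Ca$. The inequalities of von Bahr--Esseen \cite{vBE} and Doob give $\E\max_{k\le n}|M_k|^{4/3}\le Cna$. The same bound holds for $\max_{k\le n}|h(X_k)|$ and for $\max_{k<n}\int_k^{k+1}|\cL h|$, as one sees by replacing the maximum of the powers with their sum.
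\end{proof}

\end{document}
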